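# The stabilized ellipsoid embedding problem for polydisks and rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the stabilized ellipsoid embedding function of every four-dimensional polydisk and of every closed rational symplectic four-manifold with $c_1\cdot[\omega]>0$. This includes every closed toric four-manifold. Rational curves with one distinguished cusp form a complete set of obstructions. The main ingredient is a new embedding construction, which in general strictly improves on both symplectic folding and four-dimensional embeddings.

## 1. Introduction

Let $E(a,b)$ and $P(a,b)$ be the ellipsoid and polydisk in $\mathbb C^2$ with area parameters $a,b$. Write $\hookrightarrow$ for a symplectic embedding. For a symplectic four-manifold $M$, $a\ge1$ and $N\ge0$, put
$$c^N_M(a)=\inf\{r>0:\ E(1/r,a/r)\times\mathbb C^N\hookrightarrow M\times\mathbb C^N\}.$$

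### Previous results

Guth [Gu] discovered that this function is bounded when $N\ge1$. For the ball, Hind and Kerman [HK] showed that its limit at infinity is $3$, and Pelayo and Vũ Ngọc [PV] constructed the limiting embedding of the cylinder. Hind [H] obtained the upper bound $3a/(a+1)$ by folding.

McDuff and Siegel [MS2] computed the whole function for the ball, for $\mathbb{CP}^2$, for the monotone $S^2\times S^2$, and for the monotone blowups of $\mathbb{CP}^2$ at up to three points. In these cases the optimal embeddings are four-dimensional or given by folding.

For $P(1,b)$, Cristofaro-Gardiner, Hind and Siegel [CGHS] showed that the folding bound $2a/(a+2b-1)$ is sharp at odd integers $a\ge 2b-1$. They also found intervals on which $c^N=c^0$. To my knowledge, the whole function was not known for any polydisk with $b>1$ or for any non-monotone closed rational surface.

### New results

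Let $(X,\omega)$ be a closed symplectic four-manifold. Following [MS1], call $(A,p,q)$ a *sesquicuspidal triple* if:

- $p,q\ge1$ are coprime and $c_1(A)=p+q$;
- $A\in H_2(X)$ is represented by a rational symplectic curve that has one $(p,q)$ cusp and is otherwise positively immersed.

When $p$ or $q$ is $1$, the cusp is a smooth point. Put
$$\mathfrak s_X(a)=\sup_{(A,p,q)}\frac{\min(p,aq)}{\omega(A)}.$$

**Theorem A.** *Let $X$ be $S^2\times S^2$ or $\mathbb{CP}^2\#k\overline{\mathbb{CP}}^2$ with $k\ge1$. Let $\omega$ be any symplectic form on $X$ with $c_1\cdot[\omega]>0$. Then $c^N_X=\mathfrak s_X$ for all $N\ge1$. Moreover, for all real $b\ge1$ and all $N\ge 1$,*
$$c^N_{P(1,b)}=\mathfrak s_{S^2(1)\times S^2(b)}.$$

There is an equivalent answer in terms of positivity of a divisor class.

**Setting.** $X$ is a smooth projective rational surface other than $\mathbb{CP}^2$, with Kähler form $\omega$ and complex structure $J$. The curve $D\in|-K_X|$ is irreducible, has a node $o$, and meets every curve in $X$. Near $o$ we have $D=\{z_1z_2=0\}$. The curve $B\subset X$, possibly reducible or empty, does not contain $o$.

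For coprime $p\ge q$, let $\tilde X$ be the weighted blowup at $o$ in which $z_1,z_2$ have weights $p,q$. Let $\mathcal E$ be its exceptional curve and $\tilde D$ the strict transform of $D$. Then
$$\mathcal E^2=-\frac1{pq},\qquad \tilde D=D-(p+q)\mathcal E,\qquad -K_{\tilde X}=\tilde D+\mathcal E.$$
Put $L_s=[\omega]-s\mathcal E$. Call $s>0$ *admissible* if $L_s$ is big and has positive degree on every irreducible curve other than $\tilde D$. The admissible numbers form an interval starting at $0$. Let $s^*$ be its supremum.

**Theorem B.** *In this setting, for all $N\ge1$,*
$$c^N_{X\setminus B}(p/q)=\mathfrak s_X(p/q)=p/s^*.$$

The class $L_s$ is ample exactly when it is big and positive on all curves, and ampleness yields a four-dimensional embedding. Thus stabilization removes exactly one inequality, the one given by $\tilde D$.

For polydisks, the answer can be written using only four-dimensional data. Call a triple *perfect* if $A-\sum w_iE_i$ is an exceptional class, where $(w_i)$ is the weight sequence of $(p,q)$. Perfect triples are sesquicuspidal [MS1, Theorem G]. Let $\Pi_b(a)$ be the supremum of $\min(p,aq)/\omega(A)$ over the perfect triples of $S^2(1)\times S^2(b)$. Let
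$$e(a)=\inf\bigl\{e\in(0,\tfrac{a+1}2):\ c^0_{P(e,\,(a+1)/2-e)}(a)\le1\bigr\}.$$

**Corollary C.** *Let $N\ge1$, and let $X$ be as in Theorem A.*

1. *For rational $a\ge1$ and real $b\ge1$,*
$$c^N_{P(1,b)}(a)=\max\Bigl\{\Pi_b(a),\ \frac{2a}{a+1+2(b-1)e(a)}\Bigr\}.$$
*The second term is omitted if the set defining $e(a)$ is empty.*
2. *For $b>1$ and $a>2b-1$, the folding bound $c^N_{P(1,b)}(a)\le 2a/(a+2b-1)$ is sharp if and only if $a$ is an odd integer.*
3. *If $(a+1)^2/a\le(c_1\cdot[\omega])^2/[\omega]^2$, then $c^N_X(a)=c^0_X(a)$. The same holds for polydisks.*
4. *If $[\omega]=c_1$, then $c^N_X(a)\le a/(a+1)$.*

Part 3 says that stabilization changes nothing up to the accumulation point of [CGHMP]. Part 4 is the upper bound left open in [MS2] for monotone blowups at four to eight points. Together with the lower bounds proved there, it completes the computation for all monotone del Pezzo surfaces.

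As a concrete example, we obtain
$$c^N_{P(1,b)}(6)=\frac{12}{3b+4}\qquad(1\le b\le 4/3).\tag{1}$$
For $1<b<4/3$, this is smaller than both the folding bound and the four-dimensional volume bound.

The theorems do not cover rational surfaces with $c_1\cdot[\omega]\le0$. Nor do they cover open targets such as $E(1,3)$, whose compactifying divisor has a component of square less than $-2$.

### Idea of the construction

Smoothing the node of $D$ gives a torus. Inflating along it produces a product $\Sigma\times\Delta\subset X$ of a punctured torus and a disc. We cut $X$ open along $\gamma\times\Delta$, where $\gamma\subset\Sigma$ is the vanishing cycle, and lengthen both sides of the cut. In the resulting open manifold the area of $D$ is no longer a constraint, so the ellipsoid embeds. That manifold immerses back into $X$ by winding around $\Sigma$, and one extra factor $\mathbb C$ separates the sheets.

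## 2. Local tools

We use $d^cu=-\frac1{4\pi}du\circ J$, so that $d^c\log|w|^2=\frac1{2\pi}d\arg w$. Norms come from a metric on a compact ambient manifold. A form $\Omega$ *uniformly tames* $J$ if $\Omega(v,Jv)\ge\epsilon|v|^2$ for some $\epsilon>0$.

A *slow cutoff* is a smooth function $f:\mathbb R\to[0,1]$ that vanishes near $-\infty$, equals $1$ on $[-M,\infty)$, and satisfies $0\le f'\le1/M$. The constant $M$ is taken as large as needed. For one-forms $\lambda,\mu$ and a function $u$, put
$$[\lambda,\mu;u]=\mu+f(u)(\lambda-\mu).$$
In our applications, $\lambda$ is defined off a closed set $Z$, the form $\mu$ is defined near $Z$, and $u\to-\infty$ exactly at $Z$. The glued form is then $\mu$ near $Z$, and extends as $\lambda$ outside an arbitrarily small neighbourhood of $Z$.

The first lemma is a version of symplectic inflation.

**Lemma 2.1.** *Suppose that $\Omega+d\lambda$ and $\Omega+d\mu$ uniformly tame an almost complex structure $J$. Suppose that either $\lambda-\mu-d^cu$ or $du\wedge(\lambda-\mu)$ is bounded. Then $\Omega+d[\lambda,\mu;u]$ tames $J$ for all large $M$, depending only on these bounds.*

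*Proof.* The form equals
$$(1-f)(\Omega+d\mu)+f(\Omega+d\lambda)+f'\,du\wedge(\lambda-\mu).$$
It suffices to bound $du\wedge(\lambda-\mu)(v,Jv)$ from below for unit vectors $v$. In the second case this is assumed. In the first case the quantity is at least $r^2/4\pi-Cr\ge-\pi C^2$, where $r^2=du(v)^2+du(Jv)^2$. ∎

**Lemma 2.2.** *Let $\Omega_0,\Omega_1$ be closed forms taming $J$ near an embedded circle $\gamma$. There is a one-form $\kappa$, supported arbitrarily near $\gamma$, such that $\Omega_0+d\kappa$ tames $J$ and equals $\Omega_1$ near $\gamma$. If the forms already agree near a closed arc of $\gamma$, then $\kappa$ can be taken to vanish over that arc.*

*Proof.* The radial homotopy in a tubular neighbourhood gives $\Omega_1-\Omega_0=d\nu$ with $|\nu|=O(\operatorname{dist}(\cdot,\gamma))$. It also gives $\nu=0$ over the arc. Take $\kappa=[0,\nu;\log\operatorname{dist}(\cdot,\gamma)]$. ∎

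**Lemma 2.3.** *Let $O$ be a neighbourhood of $B$. Consider a compact family of one-forms $\Lambda$ on $O$ such that each $\omega+d\Lambda$ tames $J$. The family can be modified on a compact subset of $O$, preserving tameness, so that all its members vanish near $B$.*

*Proof.* Let $\sigma_B$ be a holomorphic section defining $B$. Let $\chi$ be a cutoff supported in $O$ and equal to $1$ near $B$. Put $u=\epsilon\chi\log\|\sigma_B\|^2$. Off $B$ we have $dd^cu=O(\epsilon)$. For small $\epsilon$, replace $\Lambda$ by $[\Lambda+d^cu,0;u]$. ∎

The next two lemmas are standard arguments with potentials; compare [DP] and [WN]. See also [WS] for weighted blowups and four-dimensional ellipsoid embeddings.

**Lemma 2.4.** *Let $S$ be a closed analytic curve in a smooth complex surface. Let $\alpha$ be a closed real $(1,1)$-form with positive integral on each compact irreducible component of $S$. Then near any compact subset of $S$ there is a smooth function $u$ with $\alpha+dd^cu>0$.*

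*Proof.* On the normalization of each component, choose $u_i$ with $\alpha+dd^cu_i>0$ over the given compact set. Near each singular point $P$ of $S$, choose $u_P$ with $\alpha+dd^cu_P>0$.

Give the $u_i$ small logarithmic poles over $P$, and take the regularized maximum with $u_P-M$ for large $M$. The result is a function on $S$ that equals $u_P-M$ near each $P$ and is strictly $\alpha$-subharmonic on the smooth part.

Extend it smoothly, still equal to $u_P-M$ near $P$. Then add a large multiple of $\operatorname{dist}(\cdot,S)^2$, cut off very near the singular points. ∎

Put $g_s=\frac{s}{pq}\log(|z_1|^{2q}+|z_2|^{2p})$.

**Lemma 2.5.** *Let $\Phi$ be smooth and strictly plurisubharmonic on a punctured ball in $\mathbb C^2$, with $\Phi\le g_s+O(1)$. Let $s'<s$. Then $\Phi$ can be changed arbitrarily near $0$ to a smooth strictly plurisubharmonic function whose Kähler form contains $E(s'/p,s'/q)$.*

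*Proof.* Choose $s'<s''<s$. Take the regularized maximum first with $g_{s''}+|z|^2-M$ and then with $|z|^2-M'$, where $M'\gg M\gg0$. The resulting function $\Phi'$ is torus invariant on a small ball. Near the boundary of that ball it equals $g_{s''}+|z|^2-M$.

The moment coordinates $m_i=\partial\Phi'/\partial\log|z_i|^2$ therefore satisfy $pm_1+qm_2>s''$ on this boundary. The ball is symplectomorphic to the toric domain over its moment image, which contains the triangle $pm_1+qm_2\le s'$. ∎

The last lemma isolates the mechanism behind the constructions of Polterovich, Guth and Hind [Gu, H].

**Lemma 2.6.** *Let $\phi:U\to M$ be a symplectic immersion of four-manifolds, and let $H:U\to\mathbb R$ have complete Hamiltonian flow. Suppose there is $\epsilon>0$ such that $\phi(P)=\phi(P')$ and $|H(P)-H(P')|<\epsilon$ imply $P=P'$. Then $U\times\mathbb C\hookrightarrow M\times\mathbb C$.*

*Proof.* Identify $\mathbb C$ symplectically with $\mathbb R\times(0,\epsilon)$. With the appropriate sign convention for the flow $\Psi^\xi$ of $H$, the map
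$$(P,\xi,\xi')\longmapsto\bigl(\phi(\Psi^\xi P),\ \xi,\ \xi'+H(P)\bigr)$$
is the time-one map of $\xi H$ followed by $\phi\times\mathrm{id}$. It is therefore a symplectic immersion. Two points with the same image have the same $\xi$, and their values of $H$ differ by less than $\epsilon$. Since the flow preserves $H$, the points coincide. ∎

## 3. The embeddings

**Proposition 3.1.** *If $s$ is admissible and $s'<s$, then*
$$E(s'/p,s'/q)\times\mathbb C\hookrightarrow(X\setminus B)\times\mathbb C.$$
*If $L_s$ is ample, then $E(s'/p,s'/q)\hookrightarrow X\setminus B$.*

Throughout, $\hat X\to\tilde X$ is a toric resolution of the singular points on $\mathcal E$.

### Step 1. A singular potential

Bigness is an open condition. Hence there are $s_1>s$, $\epsilon>0$ and an effective real divisor
$$Z=tD+C,\qquad t>0,\quad D\not\subset C,$$
in the class $(1-\epsilon)[\omega]$, whose weighted order at $o$ is at least $s_1$. We use the same letters for divisors and their supports. By the Poincaré–Lelong formula there is a function $\psi$ with
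$$\omega+dd^c\psi=\epsilon\omega+[Z],\qquad \psi\le g_{s_1}+O(1)\ \text{ near }o.$$

Choose a rational function $\zeta$ restricting to the coordinate on $D\setminus\{o\}\cong\mathbb C^*$. Choose a rational function $w$ vanishing simply on $D$. Together they are coordinates along $D$ outside a finite set. After rescaling $\zeta$, the circle $\gamma=D\cap\{|\zeta|=1\}$ avoids that set and $B\cup C$. Write $\zeta=e^{2\pi(x+iy)}$ with $y\in\mathbb R/\mathbb Z$.

By Lemma 2.2 there is $\kappa$, supported near $\gamma$, such that $\epsilon\omega+d\kappa$ tames $J$ and equals $dx\wedge dy+dd^c|w|^2$ near $\gamma$. Put
$$\lambda_0=d^c\psi+\kappa,\qquad \vartheta=\tfrac1{2\pi}d\arg w.$$
Near $\gamma$ we then have
$$\lambda_0=\mu_0+t\vartheta,\qquad \omega+d\mu_0=dx\wedge dy+dd^c|w|^2,\tag{2}$$
where $\mu_0$ is smooth.

### Step 2. Smoothing the node

Take a small ball about $o$ that misses $B\cup\operatorname{supp}\kappa$, and in which $C$ meets $D$ at most at $o$. Let $\sigma$ be the section defining $D$, written as $z_1z_2$ in this ball. Put $\sigma_\tau=\sigma-\tau\chi$, where $\chi$ is supported in the ball and equals $1$ near $o$. For $0<\tau\le\tau_0$ with $\tau_0$ small, the zero set $D_\tau$ is a smooth torus in which $\gamma$ is nonseparating.

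Near $\{z_2=0\}\cap\operatorname{supp}d\chi$, declare $(z_1,\sigma_\tau)$ to be holomorphic coordinates. Do the same on the other branch, and interpolate back to $J$ away from $D$. For small $\tau_0$ this gives a smooth family of almost complex structures $J_\tau$, $0\le\tau\le\tau_0$, such that:

- $J_0=J$, and $\omega$ tames every $J_\tau$;
- $J_\tau=J$ outside the ball and near $C$;
- $\sigma_\tau$ is $J_\tau$-holomorphic on a fixed neighbourhood of $D$ containing $D_\tau$.

Define
$$\psi_\tau=\psi+t\log|\sigma_\tau/\sigma|^2,\qquad \lambda_\tau=\lambda_0+\tfrac t{2\pi}d\arg(\sigma_\tau/\sigma).$$
Both extend smoothly to the complement of $Z_\tau=D_\tau\cup C$. There $\omega+d\lambda_\tau=\epsilon\omega+d\kappa$, which uniformly tames $J_\tau$. Also $\lambda_\tau-d^c_{J_\tau}\psi_\tau$ is bounded uniformly in $\tau$.

### Step 3. A punctured torus times a disc

In this step, tameness refers to $J_{\tau_0}$. Choose a circle $\gamma'\subset D_{\tau_0}\setminus(B\cup C)$ that meets $\gamma$ once and equals $\{y=0\}$ near it. Put $\Gamma=\gamma\cup\gamma'$. Let $\Sigma$ be a thin neighbourhood of $\Gamma$ in $D_{\tau_0}$.

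Extend $w$ to a neighbourhood of $\Gamma$ as the quotient of $\sigma_{\tau_0}$ by a smooth frame. Extend $\zeta$ to a tubular projection onto $\Sigma$ whose fibres are tangent to complex lines along $\Sigma$. Extend $dx\wedge dy$ to an area form $\omega_\Sigma$. In these product coordinates, the form
$$\Omega_1=\omega_\Sigma+\tfrac{i}{2\pi}dw\wedge d\bar w$$
is tame near $\Gamma$.

Apply Lemma 2.2 along $\gamma'$. This changes $\lambda_{\tau_0}$, by a smooth form vanishing near $\gamma$, to a form $\lambda'$ such that $\omega+d\lambda'$ is tame and equals $\Omega_1$ near $\Gamma$. The form $\lambda'-t\vartheta$ is smooth near $\Gamma$.

Now apply Lemma 2.2 to $\omega$ itself, first along $\gamma$ and then along $\gamma'$. This gives a smooth $\kappa'$ such that $\omega+d\kappa'$ is tame and equals $\Omega_1$ near $\Gamma$. Thus $\lambda'-t\vartheta-\kappa'$ is closed near $\Gamma$.

The restriction map $H^1(Z_{\tau_0};\mathbb R)\to H^1(\Gamma;\mathbb R)$ is onto, because $C$ meets the torus $D_{\tau_0}$ in finitely many points. So this closed germ extends to a closed one-form near $Z_{\tau_0}$. Adding the extension to $\kappa'$ gives a smooth form $\mu'$ near $Z_{\tau_0}$ such that
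$$\omega+d\mu'\ \text{ is tame},\qquad \lambda'=\mu'+t\vartheta\ \text{ near }\Gamma.$$

Choose $u'$ differing from $\psi_{\tau_0}$ by a smooth function, with $u'=t\log|w|^2$ near $\Gamma$. Shrink $\Sigma$ and choose a small $\eta>0$. Put $\Delta=\{|w|<\eta\}$. We arrange that:

- the identities above hold near $\overline{\Sigma\times\Delta}$, which misses $B\cup C$;
- (2) and $\lambda'=\lambda_\tau=\lambda_0$ hold near $Q=\{|x|\le\eta,\ |w|\le\eta\}\subset\Sigma\times\overline\Delta$.

None of these choices depends on the slow cutoff $f$ used from now on. Put
$$\Lambda'=[\lambda',\mu';u'],\qquad \omega'=\omega+d\Lambda'.$$
By Lemma 2.1, $\omega'$ is a smooth tame form on $X$. On $\Sigma\times\Delta$ it is a product:
$$\omega'=\omega_\Sigma+\omega_\Delta,\qquad \omega_\Delta=\tfrac{i}{2\pi}dw\wedge d\bar w+t\,d\bigl(f(t\log|w|^2)\,\vartheta\bigr).\tag{3}$$

### Step 4. The ellipsoid in the cut manifold

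Put
$$W=Q\cap\bigl(\{x=0\}\cup\{|w|=\eta\}\bigr),\qquad U=X\setminus W.$$
Smooth objects on $Q\cap U$ that vanish near $|x|=\eta$ extend by zero to smooth objects on $U$.

On $\hat X$, subtract from the pullback of $L_s$ a small effective exceptional divisor $\Xi$, with $-\Xi$ ample relative to $\tilde X$. By admissibility, the resulting class is positive on every component of the total transform of $Z$, except possibly the strict transform of $D$. After $\gamma$ is removed, that component becomes two open discs. So Lemma 2.4 applies on $\hat X\setminus\gamma$.

Descending to $X$, we obtain a function $\varphi$ on a neighbourhood of $Z\setminus(Q\cap\{|x|<\eta/4\})$. It is smooth off $o$, and $\omega+dd^c\varphi$ uniformly tames $J$. Near $o$,
$$g_{s_2}-O(1)\le\varphi\le g_s+O(1)\tag{4}$$
for some $s_2\in(s,s_1)$. Indeed, the pullback of $\varphi$ has logarithmic poles along $s\mathcal E+\Xi$, and this divisor lies between the pullbacks of $s\mathcal E$ and $s_2\mathcal E$ when $\Xi$ is small. In particular, $\psi-\varphi\to-\infty$ along $Z$, including at $o$.

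If $L_s$ is ample, $\varphi$ can be chosen on all of $X\setminus\{o\}$. Lemmas 2.5 and 2.3 and Moser's argument then prove the second assertion of the proposition. We continue with the first.

Let $\chi_0(x)\in[0,1]$ equal $1$ for $|x|\le\eta/3$ and $0$ for $|x|\ge2\eta/3$. Extend it by zero from $Q\cap U$ to $U$. Put
$$\mu_1=\chi_0\mu_0,\qquad \mu_2=\chi_0\mu_0+(1-\chi_0)d^c\varphi.$$
The second form is defined near $Z\cap U$, off $o$.

Each $\omega+d\mu_i$ is a convex combination of uniformly tame forms, plus an error $\chi_0'\,dx\wedge\nu$ with $\nu$ bounded on $\operatorname{supp}\chi_0'$. Since $x+iy$ is holomorphic, the Cauchy–Schwarz inequality shows that this error is absorbed by adding
$$\beta=h(x)\,dx\wedge dy.$$
Here $h\ge0$ is supported in $0<|x|<3\eta/4$ and is sufficiently large on $\operatorname{supp}\chi_0'$. Extended by zero, $\beta$ is a closed form on $U$. Thus $\omega+\beta+d\mu_1$ uniformly tames every $J_\tau$, and $\omega+\beta+d\mu_2$ uniformly tames $J$.

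Define
$$\Lambda_\tau=\bigl[\lambda_\tau,\ \mu_1;\ \chi_0t\log|w|^2+(1-\chi_0)\psi_\tau\bigr],$$
$$\Lambda^E=\bigl[\lambda_0,\ \mu_2;\ \chi_0t\log|w|^2+(1-\chi_0)(\psi-\varphi)\bigr].$$
The first boundedness hypothesis of Lemma 2.1 holds in each case. Where $\chi_0=0$ it follows from Steps 1 and 2. Elsewhere it follows from (2), because the displayed functions are $t\log|w|^2$ plus smooth terms.

Fix one slow cutoff that works for $\Lambda'$, $\Lambda^E$ and all the $\Lambda_\tau$. Then $\omega+\beta+d\Lambda_\tau$ tames $J_\tau$ on $U$, and $\omega+\beta+d\Lambda^E$ tames $J$ on $U\setminus\{o\}$.

Near $o$ we have $\Lambda^E=d^c\varphi$. By (4) and Lemma 2.5, we can change it in a small ball about $o$ so that it is smooth, remains tame, and that ball contains $E(s'/p,s'/q)$.

### Step 5. Comparing the forms

Join $\Lambda^E$ linearly to $\Lambda_0$, follow the family $\Lambda_\tau$, and join $\Lambda_{\tau_0}$ linearly to $\Lambda'$. Along this path, $\omega+\beta+d\Lambda$ tames $J$, then $J_\tau$, then $J_{\tau_0}$. So it is always symplectic.

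The path is constant near $W$. Near $Q\cap\{|w|=\eta\}$ all the primitives equal $\lambda_0$. Near $Q\cap\{x=0\}$ they all equal $\mu_0+f(t\log|w|^2)\,t\vartheta$.

Apply Lemma 2.3 in a neighbourhood of $B$ that misses $\overline{\Sigma\times\Delta}$ and the ball of Step 2. All the primitives now vanish near $B$, and (3) still holds. The Moser vector field has compact support in $U\setminus B$. Therefore
$$E(s'/p,s'/q)\hookrightarrow(U\setminus B,\ \omega'+\beta).\tag{5}$$

Both $\omega$ and $\omega'$ tame $J_{\tau_0}$ on $X$, and $\Lambda'$ vanishes near $B$. Another application of Moser's argument gives
$$(X\setminus B,\omega')\cong(X\setminus B,\omega).\tag{6}$$

### Step 6. Winding around $\Sigma$

Let $A_\pm=\{0<\pm x<\eta\}$ be the two annuli, with area form $(1+h)\,dx\wedge dy$. We construct area-preserving immersions $j_\pm:\overline{A_\pm}\to\Sigma$. They will equal the inclusion for $|x|\ge3\eta/4$ and embed every circle $\{x=\text{const}\}$.

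Identify $\Sigma$ smoothly with a neighbourhood of $\{x=0\}\cup\{y=0\}$ in $\mathbb R^2/\mathbb Z^2$, extending the coordinates near $\gamma$. Its preimage in $\mathbb R\times\mathbb R/\mathbb Z$ contains a strip around $\{y=0\}$ with infinite area in both directions. So it contains a region $\{-\eta\le x\le k(y)\}$ with the same area as $A_-$, where $k\ge0$ is smooth and supported near $y=0$.

Foliate this region by graphs over the $y$-circle, using the circles $\{x=\text{const}\}$ for $x\le-3\eta/4$. Action-angle coordinates give an area-preserving diffeomorphism from $\overline{A_-}$ onto the region. It takes circles to leaves and is the identity for $x\le-3\eta/4$. Each graph projects injectively to $\Sigma$, so projecting defines $j_-$. The construction of $j_+$ is symmetric.

Define $\phi:(U\setminus B,\omega'+\beta)\to(X\setminus B,\omega')$ to be $j_\pm\times\mathrm{id}$ on $A_\pm\times\Delta$, and the inclusion elsewhere. By (3), it is a symplectic immersion.

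On $A_\pm\times\Delta$, let $H$ be a function of $x$ that is smooth up to the boundary. Require it to vanish for $|x|\ge0.9\eta$, and to be strictly monotone with sign $\pm$ for $|x|<0.9\eta$. Extend it by zero. Its flow rotates the circles, so it is complete.

Where $|H|$ is small, $\phi$ is the inclusion. By compactness, $j_\pm$ is injective on all sufficiently thin subannuli. Hence Lemma 2.6 applies. Together with (5) and (6), it proves Proposition 3.1. ∎

## 4. Existence of obstructing curves

Following [MS2], call an irreducible rational curve $C\ne D$ *well placed* if it meets $D$ only at $o$, has one branch there, and $z_1,z_2$ vanish on that branch to coprime orders $p',q'$. After perturbing its other singularities, it gives a sesquicuspidal triple $([C],p',q')$; see [MS1]. Its strict transform satisfies
$$L_s\cdot\tilde C=\omega(C)-s\min(p'/p,\ q'/q).\tag{7}$$

McDuff and Siegel related these curves to toric models and Kronecker quivers. We use the following consequence of known results.

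**Lemma 4.1.** *Let $m\ge2$, and let $k_1,k_2$ be coprime positive integers with $k_1^2+k_2^2-mk_1k_2\le1$. There are polynomials $u,v$ of degrees $k_1,k_2$ such that $u\mid v^m-1$ and $v\mid u^m-1$.*

*Proof.* Compactify $\mathbb C^2$ to $\mathbb P(k_1,k_2,1)$. Blow up the $m$-th roots of unity on both coordinate axes, and remove the three torus-fixed points.

Gross, Pandharipande and Siebert [GPS] define genus-zero relative invariants of this surface. Consider the classes of degree one on the divisor at infinity and degree zero on the strict transforms of the axes. The invariants do not depend on the positions of the distinct blown-up points [GP, §3.2]. By their theorem and a theorem of Reineke [GP, Theorems 1 and 2], the sum of these invariants is $m\,\chi(\mathcal K)$. Here $\mathcal K$ is the moduli space of stable representations of the $m$-Kronecker quiver with dimension vector $(k_1,k_2)$.

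The inequality ensures that $\mathcal K$ is nonempty [K; GP, §4]. It is smooth and projective with no odd cohomology [R]. So some invariant is nonzero, and a stable map exists.

No component of this map lies nontrivially in the boundary, since the boundary curves are affine. The map therefore misses the strict transforms of the axes. Every nonconstant component then meets the divisor at infinity, so there is exactly one. Its coordinate functions are polynomials of degrees $k_1,k_2$. Missing the strict transforms of the axes is the stated divisibility. ∎

The reduced total transform $\hat D\subset\hat X$ of $D$ is an anticanonical cycle of smooth rational curves, and it meets every curve. By adjunction, a curve of negative square not contained in $\hat D$ is a $(-1)$-curve meeting $\hat D$ once. Consequently:

$(*)$ *Every curve of negative square on $\tilde X$, other than $\tilde D$ and $\mathcal E$, is either disjoint from $\mathcal E$ or comes from a well-placed curve whose triple is perfect.*

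The next proposition reduces every remaining obstruction to Lemma 4.1.

**Proposition 4.2.** *Suppose that $L=L_s$ is positive on every curve of negative square other than $\tilde D$, and is not pseudoeffective. Then:*

1. *there is a nef class $G$ on $\tilde X$ with $G\cdot\tilde D=0$ and $L\cdot G<0$;*
2. *there is a well-placed curve $C$ with $L\cdot\tilde C<0$.*

*Proof.* **A minimal model program.** Choose an extremal ray $R$ of $\overline{NE}(\tilde X)$ with $L\cdot R<0$. Since $[\omega]$ is nef, $\mathcal E\cdot R>0$.

Suppose $\tilde D\cdot R\ge0$. Then $K\cdot R<0$. As $\tilde X$ has Picard number at least three, the cone theorem shows that $R$ is spanned by a curve of negative square. By hypothesis this curve is $\tilde D$, a contradiction. Thus $\tilde D\cdot R<0$, so $\tilde D$ has negative square and spans $R$.

The components of $\hat D$ other than $\mathcal E$ now form a negative definite chain. Contracting $\tilde D$ gives a projective surface with at most a cyclic quotient singularity. On it $K=-\mathcal E$. The pushforward of $L$ is still not pseudoeffective, because $L$ is its pullback plus a positive multiple of $\tilde D$.

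On this surface and its further contractions, the pushforward of $[\omega]$ is nef. So every $L$-negative ray is $\mathcal E$-positive, and hence $K$-negative. Contract such rays successively; the curve $\mathcal E$ is never contracted. We reach a Mori fibre space $Y$, of Picard number $\rho\in\{1,2\}$, whose $L$-negative ray is spanned by a nef class. Its pullback $G$ proves part 1, and $G\cdot\mathcal E>0$.

**Reduction to two blowups.** The curves contracted after $\tilde D$ are $(-1)$-curves on $\hat X$. They are pairwise disjoint by negative definiteness. None meets $\mathcal E$ on $\hat X$: such a curve would miss everything else that is contracted, and its $L$-degree would remain positive.

Blow these curves down on $\hat X$. We get a smooth surface $X'$ with an anticanonical cycle $D'$, and $X'\setminus D'\cong Y\setminus\mathcal E$. In $Y$ the curve $\mathcal E$ is topologically a sphere with two points identified. Therefore
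$$\chi(X'\setminus D')=(2+\rho)-1.$$

If $\rho=2$, the chain $D'-\mathcal E$ lies in one fibre of the ruling. That fibre has exactly one further component, a $(-1)$-curve meeting the chain. Blow it down as well.

In either case we now have $\chi(X'\setminus D')=2$. The class $G$ descends to a nef class on $X'$ that is orthogonal to every component of $D'$ except $\mathcal E$.

By [GHK, Proposition 1.3], after blowing up nodes of $D'$, the pair is obtained from a smooth toric pair by blowing up smooth boundary points. The Euler characteristic shows that there are exactly two such blowups. Let $e_1,e_2$ be their exceptional classes. Let $m_1,m_2$ be the primitive ray generators of the toric divisors on which they occur, and let $m_0$ be that of $\mathcal E$.

Put $k_i=G\cdot e_i\ge0$, $k_0=G\cdot\mathcal E>0$ and $m=|\det(m_1,m_2)|$. The toric pushforward of $G$ corresponds to a possibly degenerate triangle with normals $m_i$ and lattice edge lengths $k_i$. Hence
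$$k_1m_1+k_2m_2+k_0m_0=0,\qquad 0\le G^2=mk_1k_2-k_1^2-k_2^2.$$
It follows that $k_1,k_2>0$ and $m\ge2$.

**Approximating $G$ by curves.** Choose coprime pairs $(l_1,l_2)$ whose directions converge to that of $(k_1,k_2)$, with
$$m\mid l_2,\qquad l_1^2+l_2^2-ml_1l_2\le1.$$
For $m=2$, take $(2n+1,2n)$. For $m\ge3$, such pairs are dense in direction in the open cone where the quadratic form is negative. The vector $\nu=-(l_1m_1+l_2m_2)$ is primitive, as one sees by writing $m_1=(1,0)$ and $m_2=(*,m)$.

The open torus together with the two open divisors of $m_1,m_2$ is a free quotient of $\mathbb C^2\setminus\{0\}$ by a cyclic group of order $m$. After rescaling coordinates, the two blown-up points lift to the $m$-th roots of unity on the two axes.

The polynomials of Lemma 4.1, with degrees $l_1,l_2$, therefore define a map from $\mathbb A^1$ to the complement of the boundary cycle. Its order vector at infinity is $\nu$. Since $\nu$ is primitive, the map is birational onto its image. Let $C$ be the closure of that image.

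We have $C\cdot e_i=l_i$. The intersection numbers of $C$ with the boundary components are the coordinates of $\nu$ in the cone of the fan containing it. The $e_i$ and the boundary components span the Néron–Severi group. So the classes $[C]$, suitably rescaled, converge to $G$.

Far along the sequence, the unique boundary point of $C$ lies on $\mathcal E$, possibly at a node. Thus $C$ misses the points that must be blown up to recover $\hat X$. Every node of $\hat D$ lies over $o$, and $\nu$ is primitive, so the image of $C$ in $X$ is well placed. Finally, $L\cdot G<0$ gives $L\cdot\tilde C<0$ far along the sequence. ∎

## 5. The obstruction in every dimension

**Proposition 5.1.** *If $(A,p,q)$ is a sesquicuspidal triple and $E(s/p,s/q)\times\mathbb C^N\hookrightarrow X\times\mathbb C^N$, then $s\le\omega(A)$. Hence $c^N_X\ge\mathfrak s_X$.*

McDuff and Siegel [MS1, Theorems A, D, E] proved this when $X\times\mathbb C^N$ is semipositive, which always holds for $N=1$. We adapt their counting argument to remove that assumption. We use the Gromov–Witten invariants of general closed symplectic manifolds [FO].

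*Proof.* Assume $N\ge1$. The compact ellipsoid $E(s/p,s/q,s,\dots,s)$ embeds in $V=X\times T^{2N}$ for a large torus.

Blow up a point $(o,0)\in V$ with weights $\mathbf w=(p,q,1,\dots,1)$. Take a projective toric resolution $\hat V$ that leaves the smooth cones unchanged. In particular, the cone $\langle\mathbf w,\mathbf e_3,\dots,\mathbf e_{N+2}\rangle$ is unchanged. Let $\hat A$ be the lift of $A$ with degree one on the exceptional divisor of $\mathbf w$ and degree zero on the other exceptional divisors.

Toric cutting inside the embedded ellipsoid gives symplectic forms on $\hat V$ for which $\hat A$ has area arbitrarily close to $\omega(A)-s$. These forms are deformation equivalent to a small blowup form. It therefore suffices to show that the genus-zero invariant of $\hat A$ is nonzero.

**The expected curves.** Choose a generic tame $J_X$ on $X$ that is standard near $o$. Let $\mathcal M$ be the set of $J_X$-spheres in class $A$ having a branch of orders $(p,q)$ at $o$. By [MS1, Theorems B and E], it is finite and nonempty. By genericity, these spheres pass through $o$ once and are immersed elsewhere.

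Regard them as curves in $X\times\{0\}$ for the product almost complex structure. Their lifts to $\hat V$ are immersed and have class $\hat A$. The normal bundle of a lift inside the strict transform of $X\times\{0\}$ has degree $-1$. The remaining normal directions form $\mathcal O(-1)^{\oplus N}$.

Every real Cauchy–Riemann operator on a line bundle of degree $-1$ over $S^2$ is invertible. So each lift is regular and counts $+1$.

**An inequality.** Suppose positive integers $p_i,q_i$ satisfy
$$\sum_i(p_i+q_i)\le p+q,\qquad \sum_i\min(qp_i,pq_i)\ge pq.\tag{8}$$
Then there is only one pair, and it is $(p,q)$. Indeed,
$$\min(qp_i,pq_i)\le \frac{pq\,(p_i+q_i)}{p+q},$$
with equality only when $(p_i,q_i)$ is proportional to the primitive vector $(p,q)$.

**There are no other curves.** Let $J'$ be a generic small perturbation of the product structure, standard near $(o,0)$. By Gromov compactness and genericity of $J_X$, every nonconstant $J'$-sphere of area at most $\omega(A)$ has $c_1\ge1$.

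Consider a simple sphere with one or more branches at $(o,0)$, along which $z_1,z_2$ have orders $p_i,q_i$. The dimension formula gives
$$c_1+N-1\ \ge\ \sum_i(p_i+q_i+N-1).$$
Hence $c_1\ge\sum(p_i+q_i)$, and this inequality passes to multiple covers. So the branches of the projection of any stable map in class $\hat A$ satisfy the first inequality in (8).

The ideal $(z_1^q,z_2^p,z_3^{pq},\dots,z_{N+2}^{pq})$ defines a divisor on $\hat V$. This divisor has degree $pq$ on $\hat A$ and nonpositive degree on curves over $(o,0)$. That gives the second inequality in (8).

The projection therefore has one nonconstant component. This component has a single branch at $(o,0)$, of orders $(p,q)$, and so is simple. The dimension formula forces its other vanishing orders to be $1$. Its lift already has class $\hat A$, so there are no exceptional components.

Now let $J'$ tend to the product structure, marking this branch. In a Gromov limit, consider the branches at the marked point, or adjacent to the constant tree containing it. They lie on distinct components, because the genus is zero. Each such component has $c_1\ge p_i+q_i$ by genericity of $J_X$. This gives the first inequality in (8). The argument principle applied to $z_1^q+cz_2^p$, for generic $c$, gives the second.

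Thus the limit belongs to $\mathcal M$ and there is no bubbling. The lifts also converge, as one sees in the toric chart after dividing the coordinates by their prescribed powers of the local parameter.

For $J'$ close to the product structure, the stable maps in class $\hat A$ are therefore exactly the perturbations of the lifts of $\mathcal M$. The invariant equals $\#\mathcal M>0$.

For the last assertion, note that $E(1/r,a/r)$ contains $E(s/p,s/q)$ with $s=\min(p,aq)/r$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Put $a=p/q$. Let $\mathfrak w(a)$ be the supremum of $\min(p',aq')/\omega(C)$ over well-placed curves.

Suppose $p/s>\mathfrak w(a)$. By (7), $L_s$ is positive on all well-placed curves. By $(*)$, it is positive on all curves of negative square other than $\tilde D$. Proposition 4.2 then shows that it is pseudoeffective.

For $0<s'<s$, the class $L_{s'}$ is therefore big. It is positive on the same negative curves. It is also positive on all curves of nonnegative square, since those are nef. So $s'$ is admissible, which proves $p/s^*\le\mathfrak w(a)$.

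With Propositions 5.1 and 3.1 we obtain
$$p/s^*\le\mathfrak w(a)\le\mathfrak s_X(a)\le c^N_X(a)\le c^N_{X\setminus B}(a)\le p/s^*.$$
All these quantities are equal. ∎

**Proof of Theorem A.** For $S^2\times S^2$, use $\mathbb P^1\times\mathbb P^1$ with an irreducible nodal curve $D$ of bidegree $(2,2)$. Otherwise, blow up very general smooth points of a nodal cubic, and let $D$ be its strict transform. In that case $\operatorname{Pic}X\to\operatorname{Pic}D$ is injective. In both cases $D$ meets every curve, and every curve of negative square is $D$ or a $(-1)$-curve.

By [LL], after a diffeomorphism the given symplectic form has the standard canonical class. Its cohomology class lies in the forward positive cone and is positive on all exceptional classes. It is positive on $D$ by hypothesis. So it is a Kähler class, by the Nakai–Moishezon criterion.

Cohomologous symplectic forms on a rational four-manifold are diffeomorphic; see [Sa]. Thus Theorem B applies with $B=\emptyset$. For the polydisk, take $B$ to be one fibre of each ruling, avoiding $o$.

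This proves the theorem for rational $a$. Each function involved, including $\mathfrak w$, is nondecreasing and becomes nonincreasing when divided by $a$. So they are continuous, and the equalities hold for all $a$. ∎

**Proof of Corollary C.**

*Part 1.* Put $a=p/q$ and $d=(a+1)/2-e$. Let $A_e$ be the class of $S^2(e)\times S^2(d)$, and put $G_e=A_e-p\mathcal E$. Then $G_e\cdot\tilde D=0$. Every nonzero nef class orthogonal to $\tilde D$ is a positive multiple of some $G_e$.

The class $G_e$ is nef if and only if $c^0_{P(e,d)}(a)\le1$. Indeed, if it is nef, then $A_e-s\mathcal E$ is ample for $0<s<p$, and Proposition 3.1 applies. Conversely, $c^0\le1$ implies $c^1\le1$. Theorem B then shows that $G_e$ is nonnegative on every curve other than $\tilde D$.

Next,
$$L_{p/r}\cdot G_e=d+be-\frac ar=\frac{a+1}2+(b-1)e-\frac ar.$$
A big class is positive on every nonzero nef class. So both terms of the maximum are lower bounds for $c^N$.

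If $r$ exceeds both terms, then $(*)$ and Proposition 4.2(1) show that $L_{p/r}$ is pseudoeffective. As in the proof of Theorem B, it follows that $c^N(a)\le r$.

*Part 2.* It suffices to consider well-placed curves, and we may order their contact numbers so that $p\ge q$. Fibres of the rulings contribute at most $1$, which is below the folding bound.

Any other such curve has area $d+be$, where $(d,e)$ is its bidegree. The Chern number, intersection with a ruling through $o$, and adjunction give
$$2(d+e)=p+q,\qquad e\ge q,\qquad 2de\ge pq-1.$$
With $\ell=\min(p,aq)$, we get
$$d+be=\frac{p+q}2+(b-1)e\ \ge\ \ell\,\frac{a+2b-1}{2a}.$$
This proves the bound.

If a sequence of curves approaches equality, then $p/q\to a$ and $e/q\to1$, because $b>1$. Hence $2de/q^2\to a-1$. The inequality $2de/q^2\ge p/q-1/q^2$ then forces $q=1$ eventually. So $a=p$ is an odd integer.

Conversely, for odd $a$, an embedded sphere of bidegree $((a-1)/2,1)$ gives a triple $(A,a,1)$ attaining equality. This direction is due to [CGHS].

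*Part 3.* By continuity we may take $a=p/q$. Suppose $L_s\cdot\tilde D=0$ for some $s<s^*$. Then $L_s$ is nef and big, so
$$\frac{s^2}{pq}<[\omega]^2,\qquad \frac{s(p+q)}{pq}=c_1\cdot[\omega].$$
This contradicts the hypothesis on $a$. Thus $L_s$ is positive on $\tilde D$, and hence ample, for all $0<s<s^*$. Now apply the second assertion of Proposition 3.1.

*Part 4.* Here $\omega(A)=p+q$, and $\min(p,aq)\le(p+q)\,a/(a+1)$. ∎

**Proof of (1).** The vector $(7;4,3,2^{\times6})$ reduces by Cremona moves to $(1;1)$. By the ball-packing criterion for polydisks [FM], it follows that $c^0_{P(3/2,2)}(6)=1$. Hence $e(6)\le3/2$, and Corollary C(1) gives the lower bound.

For well-placed curves, the inequalities $\omega(C)\ge\min(p',6q')$ are linear in $[\omega]$. They hold for the sphere areas $(3/2,2)$ by the embedding just found, and for $(12/7,12/7)$ by Corollary C(4). So they hold on the segment joining these two points. That segment consists of the pairs $\frac{12}{3b+4}(1,b)$ with $1\le b\le4/3$, which gives the upper bound. ∎
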